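\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{thm}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bH}{\mathbb H}
\newcommand{\sO}{\mathscr O}\newcommand{\sP}{\mathscr P}\newcommand{\sQ}{\mathscr Q}
\newcommand{\sA}{\mathscr A}\newcommand{\sB}{\mathscr B}\newcommand{\sI}{\mathscr I}
\newcommand{\Om}{\Omega}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\sing}{\mathrm{sing}}
\newcommand{\et}{\mathrm{\acute et}}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\drefl}{d_{\mathrm{refl}}}
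\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\title{Extension and pull-back of Witt differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal variety over a perfect field of characteristic $p>0$. Differential forms on the smooth locus can acquire non-logarithmic poles along exceptional divisors, even if $X$ is strongly $F$-regular. We show that de Rham--Witt forms never do. If $X$ is $F$-rational, we show that they acquire no poles at all. More generally, extension in top degree implies extension in every degree. These analogues of the theorems of Greb--Kebekus--Kov\'acs--Peternell and Kebekus--Schnell hold in all dimensions and for all $p$, without inverting $p$ and without resolution of singularities. As an application, we construct pull-back maps. For threefolds, these exist for all morphisms once $p$ is inverted.
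\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction and statement of main results}

Over the complex numbers, a form on the smooth locus of a mildly singular variety behaves as if it were defined everywhere. On a klt space it extends to every resolution \cite{GKKP}, and Kebekus proved that it can be pulled back along every morphism \cite{Keb}. Kebekus and Schnell obtained both statements for rational singularities, by showing that extension in top degree implies extension in all degrees \cite{KS}. For arbitrary normal varieties, $i$-forms extend if $i\le\codim X_\sing-2$, by \cite{vSS,Fle}.

Most of this fails in positive characteristic. Regular extension is already false for toric surfaces \cite{Gra}. Extension with logarithmic poles is known in special degrees or under additional hypotheses \cite{Kaw22,Kaw26,KW}. However, Kawakami has shown that in every characteristic it fails for certain strongly $F$-regular varieties, and that for every $n\ge3$ it fails in all degrees $1,\dots,n-1$ on some $F$-rational $n$-fold \cite[Thm.~D]{Kaw26}.

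We show that the extension theorems become true when the de Rham complex is replaced by the de Rham--Witt complex. Two notions are needed to state the results. Throughout, $k$ is a perfect field of characteristic $p>0$.

\begin{description}
\item[Reflexive Witt differentials] For a normal variety $X$, let $W_m\Om^{[i]}_X$ be the push-forward to $X$ of Illusie's sheaf $W_m\Om^i_{X_\reg}$. Let $W\Om^{[i]}_X$ be the limit of these sheaves under the truncation maps $R$. For $m=1$ one recovers the sheaf $\Om^{[i]}_X$ of reflexive differentials.

\item[$\bQ_p$-rational singularities] A \emph{Galois alteration} is a projective, surjective, generically finite morphism $Y\to X$ from a smooth variety, with a finite group $G$ of $X$-automorphisms of $Y$ such that $k(Y)^G/k(X)$ is purely inseparable. A normal variety is \emph{$\bQ_p$-rational} if $H^j_\et(Y_{\bar x},\bQ_p)^G=0$ for all $j>0$ and all geometric fibres $Y_{\bar x}$ of Galois alterations of its open subsets. It suffices to test one alteration \cite{CR,Bau}. Examples are $F$-rational varieties \cite[Thm.~C]{Bau}, quotients of smooth varieties by arbitrary finite groups, and $\bQ$-factorial klt threefolds \cite{HW}.
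\end{description}

Witt sheaves of degree zero and of top degree have been used to study singularities in \cite{CR,Bau}. Ertl and Miller \cite{EM} studied Witt differentials of all degrees on singular varieties by $h$-descent. We are not aware of an earlier extension theorem for reflexive Witt differentials of intermediate degree.

\subsubsection*{Main results}

Call a morphism $f:Y\to X$ \emph{admissible} if $Y$ is a smooth variety and $f(Y)$ meets $X_\reg$. Reflexive Witt differentials then pull back to rational forms on $Y$. The first result needs no assumption on the singularities.

\begin{thm}[Poles are logarithmic]\label{thm:log}
Let $X$ be a normal variety, $f:Y\to X$ admissible, and $D\subset Y$ a prime divisor whose generic point maps to $x\in X$. For every $m$ there exists $m'\ge m$ such that $f^*R^{m'-m}\sigma$ has at most a logarithmic pole along $D$, for all $\sigma\in W_{m'}\Om^{[i]}_{X,x}$.
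\end{thm}

\begin{defn}[Extension property]\label{def:ext}
We say that \emph{Witt $i$-forms extend} on a normal variety $X$ if the following holds. For every admissible $f:Y\to X$ and every $m$ there exists $m'\ge m$ such that $f^*\circ R^{m'-m}$ maps $W_{m'}\Om^{[i]}_X$ into $f_*W_m\Om^i_Y$.
\end{defn}

In particular, every section of $W\Om^i_{X_\reg}$ then pulls back to a section of $W\Om^i_Y$. If $f$ is a resolution of singularities, this means that $f_*W\Om^i_Y=W\Om^{[i]}_X$.

\begin{thm}[Extension Theorem, compare Theorem~\ref{thm:precise}]\label{thm:ext}
Let $X$ be a normal variety of dimension $n$. Witt $i$-forms extend on $X$ in each of the following cases.
\begin{enumerate}
\item The variety $X$ is $F$-rational or, more generally, $\bQ_p$-rational.
\item Witt $n$-forms extend on $X$.
\item We have $i<\codim X_\sing$.
\end{enumerate}
\end{thm}

\begin{thm}[Pull-back morphisms]\label{thm:pb}
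Let $f:Z\to X$ be a morphism of normal varieties, where $X$ is $\bQ_p$-rational. Assume that $f(Z)$ meets $X_\reg$, or that $\codim_X\overline{f(Z)}\le3$, or that $i\le1$. Then there is a canonical map
\[
\drefl f:H^0\bigl(X,W\Om^{[i]}_X\bigr)[1/p]\to H^0\bigl(Z,W\Om^{[i]}_Z\bigr)[1/p].
\]
In the first case, it is the usual pull-back and exists without inverting $p$. The composition law holds whenever the three maps involved are defined. On $\bQ_p$-rational varieties of dimension at most three, $\drefl$ is the unique functor that agrees with the usual pull-back for morphisms meeting the smooth locus.
\end{thm}

\subsubsection*{Discussion of the main results}

The case $m=1$ of Theorem~\ref{thm:ext} concerns ordinary forms. Given a resolution of an $F$-rational variety, there is a number $m'$ such that every reflexive form which lifts to $W_{m'}\Om^{[i]}_X$ extends regularly. Every failure of extension on such a variety is thus detected by an obstruction to lifting.

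There is also a global consequence, a form of Hodge symmetry.

\begin{cor}[Hodge symmetry]\label{cor:hodge}
Let $X$ be projective and $\bQ_p$-rational, with $k$ algebraically closed. Then $H^0(X_\reg,W\Om^i)$ is a free $W(k)$-module of rank $\dim H^i_\et(X,\bQ_p)$. If $X$ is globally $F$-regular, it vanishes for all $i>0$.
\end{cor}

Theorem~\ref{thm:pb} is less complete than its model in \cite{Keb}. We do not construct the pull-back of forms of degree at least two to singular strata of codimension at least four. Remark~\ref{rem:open} identifies the missing statement.

\subsection{Optimality of the results}

\begin{example}[Truncation is necessary]
Let $X=\{xy=z^{p^e}\}$ and $m'\ge e$. The divisor of $x$ is divisible by $p^e$, so $p^{m'-e}\dlog[x]$ is a section of $W_{m'}\Om^{[1]}_X$. Its residue along the exceptional curve with weights $(1,p^e-1,1)$ is $p^{m'-e}$. Its truncation to level $m$ therefore extends only if $m'\ge m+e$.
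\end{example}

\begin{example}[Logarithmic poles occur]
Let $X$ be the cone over an ordinary plane cubic $C$, and let $0\ne\omega\in H^0(C,W\Om^1_C)$. The blow-up of the vertex is a line bundle over $C$. If $t$ is a local fibre coordinate, then $\omega\wedge\dlog[t]$ does not depend on $t$, because $W\Om^2_C=0$. This is a reflexive Witt $2$-form with residue $\pm\omega$. The bound in Theorem~\ref{thm:ext}(3) is thus sharp.
\end{example}

\begin{example}[Pull-back to the singular locus needs denominators]
Let $p=2$ and $X=\{x^2+sy^2+tz^2=0\}\subset\mathbb A^3\times\mathbb G_m^2$. Blowing up the singular locus $Z=\{0\}\times\mathbb G_m^2$ gives a resolution whose geometric fibres over $Z$ are double lines. Hence $X$ is $\bQ_p$-rational. Since $ds\wedge dt=0$ in $\Om^2_{k(X)}$, the symbol $\{s,t\}$ is divisible by $2$ in $K_2(k(X))$, by \cite[Thm.~2.1]{BK}. We can therefore write $\dlog[s]\wedge\dlog[t]=2\sigma$, and $\sigma$ is regular on $X_\reg$ by Lemma~\ref{lem:grading}(2) below. The pull-back of $\sigma$ to $Z$ is $\frac12\dlog[s]\wedge\dlog[t]$, which is not integral.
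\end{example}

\subsection{Idea of proof and outline of paper}

The operator $F$ multiplies pole orders by $p$, while coherence bounds the pole order at each finite level. This proves Theorem~\ref{thm:log}, in Section~\ref{sec:poles}. The argument is a Witt vector version of Kawakami's criterion \cite{Kaw22}, which uses the Cartier operator.

The main task is to show that the residues vanish. For an isolated singularity, they are cohomology classes on the exceptional divisor, and one can argue with purity as in \cite{vSS}. In general we project to the singular stratum, as in \cite{GKKP,Keb}. The residues then live on projective varieties over an imperfect field $\kappa$. They may involve differentials of $\kappa$, and they need not be closed.

Section~\ref{sec:van} deals with this difficulty. A Witt form $\rho$ gives crystalline classes $[F^m\rho]$ modulo $p^m$, whose orders are unbounded unless $\rho=0$. We bound these orders using the Frobenius slopes of the geometric fibre.

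In Part~\ref{part:2}, Section~\ref{sec:fibre} obtains the required slope estimates from the decomposition theorem of Abe and Caro. Sections~\ref{sec:ext} and \ref{sec:pb} prove Theorems~\ref{thm:ext} and \ref{thm:pb}.

\subsection{Notation and global conventions}

Varieties are integral, separated and of finite type over $k$. A \emph{smooth alteration} is a proper, surjective, generically finite morphism from a smooth variety. De Rham--Witt complexes are always absolute, also for smooth schemes over a finitely generated extension of $k$. Such schemes are generic fibres of smooth $k$-schemes, and the usual theory applies by localisation. We write $\rho_m$ for the truncation of $\rho$ to level $m$, and $\phi$ for maps induced by the absolute Frobenius. An inverse system $(A_m)$ is \emph{pro-zero} if for each $m$ some transition map $A_{m'}\to A_m$ vanishes.

\part{Witt differentials}

\section{Poles of Witt differentials}\label{sec:poles}

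\subsection{Standard facts}\label{ssec:facts}

Let $Y$ be smooth. We use the following facts from \cite[Ch.~I]{Ill} and \cite[III.1.4]{IR}.
\begin{enumerate}
\item[(W1)] On $W\Om^i_Y$ we have $VF=FV=p$, $dF=pFd$ and $\phi=p^iF$. Multiplication by $p$ on $W_{m+1}\Om^i_Y$ factors as $\underline p\circ R$, with $\underline p:W_m\Om^i_Y\to W_{m+1}\Om^i_Y$ injective. In particular, $W\Om^i_Y$ has no $p$-torsion.
\item[(W2)] After restriction of scalars along Frobenius, $W_m\Om^i_Y$ is a finite iterated extension of vector bundles.
\item[(W3)] The map $F^m$ induces an isomorphism $W_m\Om^i_Y\to\mathscr H^i(W_m\Om^\bullet_Y)$.
\end{enumerate}
By (W2), regularity of a rational form can be tested in codimension one, and $W_m\Om^{[i]}_X$ is a coherent $W_m\sO_X$-module for every normal $X$.

Let $E\subset Y$ be an snc divisor, and let $E^{(r)}$ be the disjoint union of the $r$-fold intersections of its components. For the next fact, see \cite[\S1]{Mok} and \cite[Ch.~2]{NS}.
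\begin{enumerate}
\item[(W4)] The sheaves $W_m\Om^i_Y(\log E)$ also satisfy (W2). They carry an increasing filtration $\sP_r$, stable under $d$, $F$ and $R$, with $\sP_0=W_m\Om^\bullet_Y$. For $r\ge1$, residues identify $\sP_r/\sP_{r-1}$ with $W_m\Om^{\bullet-r}_{E^{(r)}}$, compatibly with $F$ and $R$. The connecting maps between the hypercohomology groups of consecutive quotients are signed sums of crystalline Gysin maps.
\end{enumerate}
If a group acts on $(Y,E)$, we always twist its action on forms and cohomology of $E^{(r)}$ by the sign of the induced permutation of the $r$ components. Residues, Gysin maps and alternating restriction maps are then equivariant.

\subsection{Polar parts}

\begin{lem}[Grading of polar parts]\label{lem:grading}
Let $\sO$ be the local ring of a prime divisor $D$ on a smooth variety, and let $K$ be its fraction field. The groups $A_m:=W_m\Om^i_K/W_m\Om^i_{\sO}$ admit gradings by $p^{1-m}\bZ_{\le0}$ with the following properties.
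\begin{enumerate}
\item The maps $R$ and $\underline p$ preserve degrees, $F$ multiplies them by $p$, and $V$ divides them by $p$.
\item The map $\underline p:A_m\to A_{m+1}$ is injective.
\item The part of degree zero is the image of the logarithmic forms.
\item The degrees occurring in a finitely generated $W_m\sO$-submodule are bounded.
\end{enumerate}
\end{lem}

\begin{proof}
By \'etale base change, $A_m$ depends only on the henselisation of $\sO$. Since $L:=k(D)$ is separably generated over $k$, this is the henselisation of $L[t]$ at $t=0$. Hence
\[
A_m=W_m\Om^i_{L[t,t^{-1}]}\big/W_m\Om^i_{L[t]}.
\]
The explicit description of these groups \cite[I.2]{Ill}, \cite[\S2]{LZ} shows that the numerator is graded by $p^{1-m}\bZ$, with $\deg[t]=1$ and with the rules listed in (1). Its part of degree zero is $W_m\Om^i_L\oplus W_m\Om^{i-1}_L\wedge\dlog[t]$. The denominator is the sum of $W_m\Om^i_L$ and all parts of positive degree. This gives (1) and (3), and (2) follows from (W1). For (4), note that $W_m(L[t])$ has non-negative degrees.
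\end{proof}

\subsection{Proof of Theorem~\ref*{thm:log}}

We use the notation of Lemma~\ref{lem:grading}. By coherence, there is a number $b$ such that the image of $W_m\Om^{[i]}_{X,x}$ in $A_m$ has degrees $\ge-b$. Choose $s$ with $p^{s+1-m}>b$, and set $m'=m+s$.

Let $\alpha\in A_{m'}$ be the polar part of $f^*\sigma$, with homogeneous components $\alpha_w$. Suppose that $R^s\alpha_w\ne0$ for some $w<0$. Then $w\le-p^{1-m}$, and
\[
V^sF^s\alpha_w=p^s\alpha_w=\underline p^sR^s\alpha_w\ne0.
\]
The polar part of $f^*F^s\sigma$ therefore has a non-zero component in degree $p^sw<-b$. This is impossible, since $F^s\sigma\in W_m\Om^{[i]}_{X,x}$. \qed

\subsection{Testing extension on an alteration}

\begin{lem}[Descent of regularity]\label{lem:descent}
Let $h:Z'\to Z$ be a smooth alteration of a normal variety, and let $p^e$ be the $p$-part of its degree. If $\sigma\in W_{m+e}\Om^i_{k(Z)}$ and $h^*\sigma$ is regular over the generic point of a prime divisor $D\subset Z$, then $R^e\sigma$ is regular along $D$.
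\end{lem}

\begin{proof}
Over a neighbourhood of that point, $h$ is a finite morphism of smooth varieties. There is thus a trace map with $h_*h^*=\deg h$, see \cite[II.4]{Gro} or \cite[\S2]{CR}. Hence $p^e\sigma=\underline p^eR^e\sigma$ is regular, and Lemma~\ref{lem:grading}(2) applies.
\end{proof}

Given a smooth alteration $\pi:Y\to X$ of a normal variety, define coherent sheaves of polar parts by
\[
\sQ_m:=\operatorname{Image}\Bigl(W_m\Om^{[i]}_X\to\pi_*\bigl(W_m\Om^i_{k(Y)}/W_m\Om^i_Y\bigr)\Bigr).
\]
We say that Witt $i$-forms \emph{extend at} $x\in X$ if the system of stalks $(\sQ_{m,x})_m$ is pro-zero.

\begin{lem}[Local nature of extension]\label{lem:local}
Extension at $x$ does not depend on the choice of a smooth alteration of a neighbourhood of $x$. Witt $i$-forms extend on $X$ if and only if they extend at every point.
\end{lem}

\begin{proof}
Two smooth alterations are dominated by a third \cite{dJ}, so the first statement follows from Lemma~\ref{lem:descent}. Extension on $X$ implies extension at every point, by taking $f=\pi$.

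Conversely, assume extension at every point and fix $m$. The supports of the images of $\sQ_{m'}\to\sQ_m$ form a decreasing sequence of closed sets with empty intersection. Hence $(\sQ_m)$ is pro-zero. Now let $f:Z\to X$ be admissible. Take a closed point of the generic fibre of $Z\times_XY\to Z$, and a smooth alteration $Z'$ of its closure. Then $Z'\to Z$ is a smooth alteration, and $Z'\to X$ factors through $Y$. Forms that are regular on $Y$ are regular on $Z'$. By Lemma~\ref{lem:descent}, they are regular on $Z$ after a fixed truncation.
\end{proof}

\section{A vanishing theorem over imperfect fields}\label{sec:van}

\begin{setting}\label{set:kappa}
Let $\kappa$ be a finitely generated extension of $k$, with separating transcendence basis $x_1,\dots,x_d$. Let $\Lambda$ be a Cohen ring of $\kappa$ over $W(k)$. Lift the $x_\nu$ to $\Lambda$, and let $\phi$ be the Frobenius lift with $\phi(x_\nu)=x_\nu^p$. For a smooth projective $\kappa$-scheme $P$, set
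\[
\bH^q_m(P):=\bH^q(P,W_m\Om^\bullet_P),\qquad M^j(P):=H^j_{\mathrm{crys}}(P/\Lambda)/\text{torsion},
\]
and $H^j(P):=M^j(P)[1/p]$. The first group is crystalline cohomology relative to $W_m(k)$. The second is a finite free $\Lambda$-module with Frobenius and Gauss--Manin connection. We write $H^a_\dR$ for the cohomology of the de Rham complex of a module with connection.

An \emph{operator} is a homogeneous $\bZ$-linear combination of compositions of pull-back maps and of Gysin maps of smooth divisors, all between smooth projective $\kappa$-schemes. Operators act on each of these groups.
\end{setting}

Let $\rho\in H^0(P,W\Om^q_P)$. By (W1), the form $(F^m\rho)_m$ is closed. It defines a class $c_m(\rho)\in\bH^q_m(P)$. By (W1) and (W3),
\begin{equation}\label{eq:cm}
\phi\,c_m(\rho)=p^qc_m(F\rho),\qquad\text{and}\qquad c_m(\rho)=0\ \Rightarrow\ \rho_m=0.
\end{equation}

\begin{thm}[Vanishing of Witt forms]\label{thm:van}
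In Setting~\ref{set:kappa}, let $u$ be a finite tuple of operators with source $P$, and let $K^j\subseteq H^j(P)$ be their common kernel. Assume that all slopes of $K^j$ are less than $j$, for each $0\le j\le q$. If $\rho\in H^0(P,W\Om^q_P)$ satisfies $u\bigl(c_m(F^s\rho)\bigr)=0$ for all $m\ge1$ and $s\ge0$, then $\rho=0$.
\end{thm}

For $j=0$, the assumption means that $K^0=0$. In the rest of this section, constants $C,C',\dots$ are independent of $m$ and $s$.

\subsection{Preparation for the proof of Theorem~\ref*{thm:van}}

\begin{rem}[Spreading out]\label{rem:spread}
Finitely many schemes $P$ and operators descend to a smooth affine $\mathbb F_p$-variety $B$, along a dominant map $\Spec\kappa\to B$. The $H^j(P)$ are pulled back from the convergent $F$-isocrystals given by relative crystalline cohomology over $B$. These are overconvergent \cite[Cor.~5.4]{Laz}. They are pure and satisfy hard Lefschetz by \cite{KM}. Operators commute with Frobenius up to Tate twist, so they are morphisms of overconvergent isocrystals \cite{Ked04}. The slopes of their kernels and cokernels over $\kappa$ equal the slopes at a general closed point of $B$, by \cite[\S2.3]{Kat}.
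\end{rem}

\begin{lem}[Horizontal splitting]\label{lem:split}
Let $M=M^j(P)$, and let $\iota:M'\to M$ be the kernel of the map $u:M\to M''$ induced by the operators. There are a constant $C$ and horizontal maps $v:M''\to M$ and $w:M\to M'$ such that $\iota w+vu=p^C$ and $w\iota=p^C$.
\end{lem}

\begin{proof}
A pure overconvergent $F$-isocrystal on $B$ is semisimple as an overconvergent isocrystal \cite[\S4.3]{AC}. The kernel and the image of $u$ are therefore horizontal direct summands after inverting $p$. Pull back to $\Lambda$ and clear denominators.
\end{proof}

The maps $v$ and $w$ need not commute with $\phi$.

\begin{lem}[Leray filtration modulo $p^m$]\label{lem:leray}
The groups $\bH^q_m(P)$ have filtrations $\bH^q_m(P)=L^0\supseteq\dots\supseteq L^{q+1}=0$ that are preserved by $\phi$ and by all operators. For any finite collection of schemes $P$, there are a constant $C$ and maps
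\[
\varepsilon:L^a\bH^q_m(P)\to H^a_\dR\bigl(M^{q-a}(P)/p^m\bigr),
\]
which commute with $\phi$ and with operators, and satisfy $p^C\ker\varepsilon\subseteq L^{a+1}$.
\end{lem}

\begin{proof}
Write $\Lambda_m=\Lambda/p^m$. Compute $\bH^q_m(P)$ by divided power de Rham complexes of embeddings into smooth $\Lambda_m$-schemes, and filter these by the number of differentials coming from $\Lambda_m$. This gives the Leray spectral sequence \cite[V.3.6]{Ber},
\[
E_2^{a,j}=H^a_\dR\bigl(H^j_{\mathrm{crys}}(P/\Lambda_m)\bigr)\Longrightarrow\bH^{a+j}_m(P).
\]
It is functorial for pull-back and for $\phi$. A Gysin map is the connecting map of a residue sequence \cite[Ch.~2]{NS}. The graded pieces of that sequence are the relative residue sequences tensored with $\Om^a_{\Lambda_m}$, and these are exact. Gysin maps thus also induce morphisms of spectral sequences, given on $E_2$ by the relative Gysin maps.

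The universal coefficient sequence reads
\[
0\to H^j_{\mathrm{crys}}(P/\Lambda)/p^m\to H^j_{\mathrm{crys}}(P/\Lambda_m)\to H^{j+1}_{\mathrm{crys}}(P/\Lambda)[p^m]\to0.
\]
Its last term, and the torsion of $H^j_{\mathrm{crys}}(P/\Lambda)$, are killed by a fixed power of $p$. Multiplying by this power gives natural maps $E_2^{a,j}\to H^a_\dR(M^j(P)/p^m)$. They are isomorphisms in the quotient category of sequences of abelian groups, indexed by $m$, modulo sequences killed by a fixed power of $p$.

In this category the spectral sequence degenerates at $E_2$, by Deligne's argument \cite{Del}. Indeed, we may assume that $P$ has pure dimension $\delta$. An ample class $\ell$ acts on the spectral sequence, and hard Lefschetz gives a horizontal primitive decomposition of $H^*(P)$. Assume that the differentials before $d_r$ vanish, $r\ge2$. Then $\ell^{\delta-j+1}$ kills the primitive part of $E_r^{a,j}$ and is injective on $E_r^{a+r,j-r+1}$. So $d_r$ vanishes on primitive parts, and hence everywhere.

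Write $E_\infty=Z_\infty/B_\infty$ with $B_\infty\subseteq Z_\infty\subseteq E_2$. We have shown that a fixed power of $p$ kills $B_\infty$. Multiplication by this power defines a natural map $E_\infty\to E_2$ whose kernel is killed by the same power. Let $\varepsilon$ be the composition $L^a\to E_\infty\to E_2\to H^a_\dR$, using the same powers of $p$ for all $P$ in the collection.
\end{proof}

\begin{lem}[Kernel of Frobenius]\label{lem:frob}
Let $M$ be a finite free $\Lambda$-module with integrable connection and a horizontal injection $\phi^*M\to M$, all of whose slopes are at most $\lambda$. There is a constant $C$ such that the kernel of $\phi^s$ on $H^a_\dR(M/p^m)$ is killed by $p^{\lceil(a+\lambda)s\rceil+C}$.
\end{lem}

\begin{proof}
The map $\phi^s$ is the composition
\[
H^a_\dR(M/p^m)\to H^a_\dR(\phi^{s*}M/p^m)\to H^a_\dR(M/p^m).
\]
By the Dieudonn\'e--Manin classification, the image of $\phi^{s*}M\to M$ contains $p^{\lceil\lambda s\rceil+C}M$. This injection thus has a horizontal inverse up to the factor $p^{\lceil\lambda s\rceil+C}$, which consequently kills the kernel of the second arrow.

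For the first arrow, write $\phi^{s*}M=\bigoplus x^\beta\otimes M$, summed over $0\le\beta_\nu<p^s$. The derivation $\theta_\nu=x_\nu\partial/\partial x_\nu$ acts on the summand $x^\beta\otimes M$ as $\beta_\nu+p^s\theta_\nu$. In terms of the forms $\dlog x_\nu$, the de Rham complex of $\phi^{s*}M$ is therefore a direct sum of complexes of abelian groups. The summand $\beta=0$ is $(M\otimes\Om^\bullet_\Lambda,p^s\nabla)$, and an $a$-form $\omega$ pulls back to $p^{as}\omega$ in this summand. If the pull-back is exact modulo $p^m$, then $p^{as}\omega\equiv p^s\nabla\omega'$ for some $\omega'$. So $p^{as}$ kills the kernel of the first arrow.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:van}}

Let $S_m\subseteq\bH^q_m(P)$ be the subgroup generated by the classes $c_m(F^s\rho)$, $s\ge0$. Then $u(S_m)=0$, and $\phi(S_m)\subseteq p^qS_m$ by \eqref{eq:cm}. We show by induction on $a$ that a power of $p$, independent of $m$, maps $S_m$ into $L^a$.

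The case $a=0$ is trivial. For the inductive step, let $a\le q$. After multiplying $\rho$ by a power of $p$, we may assume that $S_m\subseteq L^a$ for all $m$. Set $j=q-a$, and let $p^{e_m}$ be the exponent of the group $\varepsilon(S_m)$. By Lemma~\ref{lem:leray}, it suffices to bound the numbers $e_m$.

We use the notation of Lemma~\ref{lem:split}. Any $t\in\varepsilon(S_m)$ is killed by $u$, so that $p^Ct=\iota w(t)$. If $K^j=0$, we are done. Otherwise, the largest slope $\lambda$ of $K^j$ satisfies $0\le\lambda<j$, and in particular $q>0$. Set $s=\lceil e_m/q\rceil$. Then
\[
\phi^st\in p^{qs}\varepsilon(S_m)=0.
\]
Since $\iota$ commutes with $\phi$, we obtain $\iota\phi^sw(t)=0$. Applying $w$ gives $\phi^s\bigl(p^Cw(t)\bigr)=0$. Lemma~\ref{lem:frob}, applied to $M'$, now bounds the order of $w(t)$, and hence that of $t$. We find that
\[
e_m\le(a+\lambda)s+C'\le\frac{a+\lambda}{q}\,e_m+C''.
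\]
As $a+\lambda<q$, the $e_m$ are bounded. This completes the induction.

Since $L^{q+1}=0$, there is a constant $C$ with $c_m(p^C\rho)=0$ for all $m$. By \eqref{eq:cm} we have $p^C\rho=0$, and so $\rho=0$ by (W1). \qed

\part{Extension and pull-back}\label{part:2}

\section{Slopes of exceptional fibres}\label{sec:fibre}

\begin{construction}[Adapted alterations]\label{cons:adapted}
Let $X$ be a normal variety of dimension $n$, and let $\eta\in X$ be a point of codimension $c\ge2$. Shrink $X$ to an affine neighbourhood, and choose functions $x_1,\dots,x_{n-c}$ that restrict to a transcendence basis of $k(\eta)$. Let $\kappa_0=k(x_1,\dots,x_{n-c})$, and let $\overline X$ be a projective closure of the generic fibre of $X\to\mathbb A^{n-c}$. Then $\overline X$ has dimension $c$ over $\kappa_0$, and $\eta$ is a closed point of it.

Pass to the perfect closure of $\kappa_0$, take the reduced scheme, and blow up the point over $\eta$. Apply de Jong's theorem on Galois alterations \cite[Thm.~5.13]{dJ}, and descend to a finite purely inseparable extension $\kappa/\kappa_0$. We obtain an integral, smooth, projective $\kappa$-scheme $Y$, a generically finite morphism $\pi:Y\to\overline X$, and a finite group $G$ of automorphisms of $Y$ over $\overline X\otimes_{\kappa_0}\kappa$, such that
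\begin{enumerate}
\item the extension $k(Y)^G/k(X)$ is purely inseparable, and
\item the set $E:=\pi^{-1}(\eta)$ is an snc divisor whose strata are smooth over $\kappa$.
\end{enumerate}
We call this an \emph{adapted alteration} at $\eta$. It spreads out to a Galois alteration of a neighbourhood of $\eta$ in $X$. We write $Y_\eta:=Y\times_{\overline X}\Spec\sO_{X,\eta}$, and consider the condition
\begin{equation}\label{eq:star}
H^{c-1}_\et(E_{\bar\kappa},\bQ_p)^G=0.
\end{equation}
\end{construction}

For $r\ge2$, let $u_r:H^j(E^{(r)})\to H^{j+2}(E^{(r-1)})$ be the signed sum of Gysin maps. For $r=1$, let $u_1$ be the composition $H^j(E^{(1)})\to H^{j+2}(Y)\to H^{j+2}(E^{(1)})$ of the Gysin map and the restriction.

\begin{prop}[Slope estimates]\label{prop:slopes}
Given an adapted alteration, let $1\le r\le c$ and $\delta:=c-r=\dim E^{(r)}$.
\begin{enumerate}
\item If $j\ne\delta$, then all slopes of $\ker u_r\subseteq H^j(E^{(r)})$ are less than $j$.
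\item If \eqref{eq:star} holds, then all slopes of $(\ker u_r)^G\subseteq H^\delta(E^{(r)})$ are less than $\delta$.
\item Assume that $H^j_\et(E_{\bar\kappa},\bQ_p)^G=0$. Then
\[
K^j_E:=\ker\bigl(H^j(E^{(1)})\to H^j(E^{(2)})\bigr)^G
\]
has no slope $0$. If moreover $j=1$ or $j\ge c-1$, all its slopes are less than $j$.
\end{enumerate}
\end{prop}

\subsection{Preparation for the proof of Proposition~\ref*{prop:slopes}}

We spread out and specialise to a general closed point, as in Remark~\ref{rem:spread}. This preserves the slopes in question. It also preserves the \'etale cohomology of $E$, because the higher direct images of $\bZ/p$, and hence those of all $\bZ/p^m$, are locally constant on one dense open set.

For the rest of this section, we may therefore assume that $\kappa$ is finite. The scheme $Y$ is smooth and projective of pure dimension $c$, the morphism $\pi$ is generically finite on each component, and $E$ is the preimage of a finite set $x$ of closed points. We write $H^*$ for rigid cohomology, and a subscript $[\lambda]$ for the part of slope $\lambda$. By \cite[Thm.~5.4.1]{Ked06}, the slopes of $H^t(Z)$ for a projective scheme $Z$ lie in the interval
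\begin{equation}\label{eq:bounds}
\bigl[\max(0,t-\dim Z),\ \min(t,\dim Z)\bigr].
\end{equation}
The Mayer--Vietoris spectral sequence
\begin{equation}\label{eq:MV}
E_1^{r-1,t}=H^t(E^{(r)})\Longrightarrow H^{t+r-1}(E)
\end{equation}
degenerates at $E_2$, since its $t$-th row is pure of weight $t$. The same holds for its analogue in geometric \'etale $\bQ_p$-cohomology, whose $E_1$-page is, after extension of scalars, the slope zero part of the $E_1$-page above \cite[II.5]{Ill}.

\begin{lem}[Lowest slope in high degree]\label{lem:DT}
For $T\ge c$, the space $H^T(E)_{[T-c+1]}$ is contained in the image of $H^{T-2}(E^{(1)})\to H^T(Y)\to H^T(E)$. In particular, it is pure of weight $T$.
\end{lem}

\begin{proof}
We use the six operations for overholonomic arithmetic $\mathscr D$-modules, written in the notation of perverse sheaves. They compute the rigid cohomology of smooth and of projective varieties \cite{AL}. The direct image $\sA$ of the constant object under $\pi$ is pure. After forgetting Frobenius, it is a direct sum of shifted simple perverse objects \cite[\S4.3]{AC}. Write
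\[
\sA=\sI\oplus\sB\oplus\sB_0,
\]
where the summands of $\sI$ have support of dimension $c$, those of $\sB_0$ have finite support, and $\sB$ collects the others.

If a simple perverse object has support of positive dimension, then its stalk $x^*$ lives in negative degrees and its costalk $x^!$ in positive degrees. This has two consequences. First, $x^!\sB\to x^*\sB$ is zero on cohomology. Second, $x^*\sI$ lives in degrees less than $c$, since $\sI[c]$ is perverse by generic finiteness.

Let $\Sigma=x\cup\operatorname{supp}\sB$, and let $D$ be the closure of $\pi^{-1}(\Sigma)\setminus E$. Then $\dim D\le c-1$ and $\dim(D\cap E)\le c-2$. The set $E\setminus D$ is open in $\pi^{-1}(\Sigma)$ and is contracted to $x$. Extension by zero therefore gives a morphism $x_*R\Gamma_c(E\setminus D)\to\sA|_\Sigma$, whose component in $\sB$ factors through $x^!\sB$. It follows that the image of
\[
H^T_c(E\setminus D)\to H^T(E)=H^T(x^*\sA)
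\]
lies in $H^T(x^*\sB_0)=H^T(x^!\sB_0)$. It is thus contained in the image of $H^T(x^!\sA)=H^T_E(Y)$.

By \eqref{eq:bounds}, the slopes of $H^T(D\cap E)$ are at least $T-c+2$. Hence $H^T(E)_{[T-c+1]}$ comes from $H^T_c(E\setminus D)$, and so from $H^T_E(Y)$. Finally, the cokernel of $H^{T-2}(E^{(1)})(-1)\to H^T_E(Y)$ has weights greater than $T$. These two groups therefore have the same image in $H^T(Y)$.
\end{proof}

\subsection{Proof of Proposition~\ref*{prop:slopes}}

By \eqref{eq:bounds}, the slopes of $H^j$ are at most $j$, and less than $j$ if $j$ exceeds the dimension. In the remaining cases we need to exclude the slope $j$.

\subsubsection*{Proof of (1)}

Let $j<\delta$. Set $t=2\delta-j$, $\lambda=\delta-j$ and $T=t+r-1$. Then $T\ge c$ and $\lambda=T-c+1$. The space $H^j(E^{(r)})_{[j]}$ is Poincar\'e dual to $H^t(E^{(r)})_{[\lambda]}$. We must show that the image of the transpose of $u_r$ contains the latter. By \eqref{eq:bounds}, we have $H^t(E^{(r+1)})_{[\lambda]}=0$.

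If $r\ge2$, the transpose is the differential $H^t(E^{(r-1)})\to H^t(E^{(r)})$ of \eqref{eq:MV}. In slope $\lambda$, its cokernel is $(E_2^{r-1,t})_{[\lambda]}$. This is a subquotient of $H^T(E)_{[\lambda]}$ of weight $t<T$, and so it vanishes by Lemma~\ref{lem:DT}.

If $r=1$, then $T=t$, and the transpose is $u_1:H^{t-2}(E^{(1)})\to H^t(E^{(1)})$. The restriction $H^t(E)_{[\lambda]}\to H^t(E^{(1)})_{[\lambda]}$ is surjective by \eqref{eq:MV}. Lemma~\ref{lem:DT} gives the claim.

\subsubsection*{Proof of (2)}

By \eqref{eq:bounds}, we have $H^\delta(E^{(r+1)})_{[0]}=0$. The dual of $(E_2^{r-1,\delta})_{[0]}$ is therefore $(\ker u_r)_{[\delta]}$ if $r\ge2$, and all of $H^\delta(E^{(1)})_{[\delta]}$ if $r=1$. Up to extension of scalars, $(E_2^{r-1,\delta})_{[0]}$ is a subquotient of $H^{c-1}_\et(E_{\bar\kappa},\bQ_p)$. It has no $G$-invariants by \eqref{eq:star}.

\subsubsection*{Proof of (3)}

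We have $K^j_E=(E_2^{0,j})^G$, so the slope $0$ does not occur. For $j=1$, this space is the kernel of a map induced by a homomorphism of Albanese varieties. It is thus the first cohomology of an abelian variety. Its slopes are symmetric about $1/2$, so the slope $1$ does not occur either. For $j=c-1$, the proof of (2) shows that $H^{c-1}(E^{(1)})^G$ has no slope $c-1$. \qed

\section{Proof of the Extension Theorem}\label{sec:ext}

\begin{thm}[Criterion for extension]\label{thm:precise}
Let $X$ be a normal variety of dimension $n$.
\begin{enumerate}
\item If every singular point of codimension at most $i$ has an adapted alteration satisfying \eqref{eq:star}, then Witt $i$-forms extend on $X$.
\item If Witt $n$-forms extend on $X$, then every adapted alteration satisfies \eqref{eq:star}.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:ext} follows at once. The hypothesis of (1) holds by definition if $X$ is $\bQ_p$-rational. It holds by (2) if Witt $n$-forms extend, and it is empty if $i<\codim X_\sing$.

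\subsection{Proof of Theorem~\ref*{thm:precise}(1)}

By Lemma~\ref{lem:local}, it suffices to prove extension at each point $\eta$. This is clear at smooth points. Let $\eta$ be singular, of codimension $c$. By induction on $c$, we may assume extension at all other points of $\Spec\sO_{X,\eta}$. Choose an adapted alteration, satisfying \eqref{eq:star} if $c\le i$, and use it to define the modules $\sQ_{m,\eta}$.

\subsubsection*{Step 1: passage to the limit}

Fix $m$. By the inductive hypothesis, the image of $\sQ_{m',\eta}\to\sQ_{m,\eta}$ is supported at the closed point when $m'$ is large. It then has finite length, so these images stabilise. The system is thus Mittag-Leffler, and it is pro-zero if its limit vanishes.

Let $(\xi_m)$ be an element of the limit. Each $\xi_m$ is the polar part of a form $\tau_m=\pi^*\sigma_m$, where $\sigma_m\in W_m\Om^{[i]}_{X,\eta}$ can be chosen as a truncation from an arbitrarily high level. By the inductive hypothesis and Theorem~\ref{thm:log}, we may then assume that $\tau_m$ is regular on $Y_\eta\setminus E$ and logarithmic at the generic points of $E$. By (W4),
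\[
\tau_m\in H^0\bigl(Y_\eta,W_m\Om^i_Y(\log E)\bigr)^G.
\]

\subsubsection*{Step 2: the highest residue}

Assume that $(\xi_m)\ne0$. Let $r\ge1$ be minimal such that all $\tau_m$ lie in $\sP_r$. Their residues on $E^{(r)}$ depend only on the $\xi_m$, and are therefore compatible with truncation. They define a non-zero, $G$-invariant form
\[
\rho\in H^0\bigl(E^{(r)},W\Om^{i-r}_{E^{(r)}}\bigr).
\]

For any $s\ge0$, the form $F^{m+s}\tau_{2m+s}$ is a closed section of $\sP_rW_m\Om^i_Y(\log E)$ on $Y_\eta$, with residue $(F^{m+s}\rho)_m$. So the class $c_m(F^s\rho)$ lifts to the hypercohomology of $\sP_r$, and is killed by the connecting map. For $r\ge2$, this says that
\[
u_r\bigl(c_m(F^s\rho)\bigr)=0.
\]
For $r=1$, it says that the Gysin image of $c_m(F^s\rho)$ vanishes on $Y_\eta$. Restricting to $E^{(1)}$ gives the same equation.

\subsubsection*{Step 3: end of proof}

Apply Theorem~\ref{thm:van} to $P=E^{(r)}$ and $q=i-r$, with the operators $u_r$ and $g-1$ for $g\in G$. For $j\ne c-r$, the slope hypothesis holds by Proposition~\ref{prop:slopes}(1). The degree $j=c-r$ lies in the range $j\le q$ only if $c\le i$, and then Proposition~\ref{prop:slopes}(2) applies. We obtain $\rho=0$, a contradiction. \qed

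\subsection{Proof of Theorem~\ref*{thm:precise}(2)}

Given an adapted alteration at $\eta$, set
\[
N_m:=H^0\bigl(E,W_m\Om^n_Y(\log E)/W_m\Om^n_Y\bigr),\qquad N:=\varprojlim N_m,\qquad\nu:=\sum_{g\in G}g.
\]
By Lemma~\ref{lem:grading}(2), $N$ has no $p$-torsion. Since $V\phi=p^{n+1}$, the map $\phi$ is injective on $N$.

\subsubsection*{Step 1: vanishing of $N^G$}

We use Baudin's Grauert--Riemenschneider theorem \cite[Thm.~A and \S1.3]{Bau}, applied to the Stein factorisation of the spread-out alteration. It gives a number $e$ such that the Cartier operator is nilpotent on $p^eR^1\pi_*W_m\Om^n_Y$, for every $m$. Truncation is the composition of $F$ with the Cartier operator, so these sheaves form a pro-zero system.

Let $\rho\in N^G$. It follows that each $p^e\rho_m$ lifts to a form $\tau_m\in H^0(Y_\eta,W_m\Om^n_Y(\log E))$. By Galois descent, $\nu\tau_m$ is defined over $k(Y)^G$. Choose $s$ such that the $p^s$-th power of this field lies in $k(X)$. Then $\phi^s\nu\tau_m=\pi^*\sigma_m$ for some $\sigma_m\in W_m\Om^n_{k(X)}$.

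By Lemma~\ref{lem:descent}, a fixed truncation of $\sigma_m$ is a reflexive Witt differential near $\eta$. Since Witt $n$-forms extend at $\eta$, the compatible system of polar parts $p^e|G|\,\phi^s\rho$ is zero. Hence $\rho=0$.

\subsubsection*{Step 2: duality}

The sheaf $W_m\Om^n_Y$ is dualising for $W_m\sO_Y$, and truncation is dual to $\underline p$, by \cite{Eke}. If $I_E$ is the ideal of $E$, the dual of $W_mI_E$ is $W_m\Om^n_Y(\log E)$, by \cite[\S3]{Hyo}. The quotient of these two sheaves is therefore dualising for $W_m\sO_E$. By Grothendieck duality, $N_m$ is the Matlis dual of the $W_m(\kappa)$-module $H^{c-1}(E,W_m\sO_E)$, which has finite length.

Since $\nu N\subseteq N^G=0$, the system $(\nu N_m)$ is pro-zero. Dually, $\nu$ kills $\varinjlim_{\underline p}H^{c-1}(E,W_m\sO_E)$. This remains true after the ind-\'etale base change to the separable closure of $\kappa$. Over that field, $\phi-1$ is surjective on the finite length modules $H^*(E,W_m\sO_E)$. The Artin--Schreier--Witt sequences then embed $H^{c-1}_\et(E_{\bar\kappa},\bQ_p/\bZ_p)$ into the direct limit. So $\nu$ kills this group, and with it the subgroup $H^{c-1}_\et(E_{\bar\kappa},\bZ_p)\otimes\bQ_p/\bZ_p$. This implies \eqref{eq:star}. \qed

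\section{Pull-back morphisms}\label{sec:pb}

We follow the plan of \cite[\S\S6--7]{Keb}, with Theorem~\ref{thm:van} in place of rational chain connectedness. Let $X$ be $\bQ_p$-rational and $\sigma\in H^0(X,W\Om^{[i]}_X)$. By Theorem~\ref{thm:ext}, $\sigma$ induces a regular form $\sigma_Y$ on every smooth alteration $Y$ of an open subset of $X$.

For an extension $K\subseteq K'$ of finitely generated fields over $k$, the map $W\Om^i_K\to W\Om^i_{K'}$ is injective. For finite extensions, this follows from the trace and (W1). For $K'=K(t)$, it follows from (W2) and the retraction $K[t]\to K$.

\subsection{The value of a form at a point}

\begin{prop}[Existence of values]\label{prop:value}
Let $\eta\in X$. Assume that $\eta$ is a smooth point, or has codimension $c\le3$, or that $i\le1$. Then there is a unique $\sigma(\eta)\in W\Om^i_{k(\eta)}[1/p]$ with the following property. For every smooth alteration $Y$ of a neighbourhood of $\eta$ and every $y\in Y$ over $\eta$, the forms $\sigma_Y$ and $\sigma(\eta)$ have the same image in $W\Om^i_{k(y)}[1/p]$.
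\end{prop}

\begin{proof}
Uniqueness follows from injectivity. Since two alterations are dominated by a third, injectivity also shows that it suffices to treat one $Y$. If $\eta$ is smooth, take $Y=X_\reg$. Otherwise, take an adapted alteration.

Let $\kappa'$ be the residue field of the point of $\overline X\otimes_{\kappa_0}\kappa$ over $\eta$. It is purely inseparable over $k(\eta)$. It is separable over $\kappa$, because the smooth $\kappa$-scheme $E^{(1)}$ maps to $\Spec\kappa'$. Choose a finite Galois extension $\kappa''/\kappa'$ over which $P:=E^{(1)}\otimes_{\kappa'}\kappa''$ has a rational point $z$. Let $h:P\to\Spec\kappa''$ be the structure map, and set
\[
\tau:=z^*\sigma_Y,\qquad\rho:=\sigma_Y|_P-h^*\tau.
\]

We apply Theorem~\ref{thm:van} over $\kappa''$. The operators are the alternating restriction to $E^{(2)}$, the maps $g-1$ for $g\in G$, and $z^*$. They kill all $F^s\rho$, and hence all $c_m(F^s\rho)$. By Zariski's main theorem, $G$ permutes the connected components of the geometric fibre transitively, so $K^0=0$. For $0<j\le i$, our assumptions give $j=1$ or $j\ge c-1$, and Proposition~\ref{prop:slopes}(3) applies. We conclude that $\rho=0$.

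Since $h^*$ is injective and $\sigma_Y|_P$ is Galois invariant, $\tau$ descends to $\kappa'$. For $s$ large, $\phi^s\tau$ is defined over $k(\eta)$. So is $V^s\phi^s\tau=p^{(i+1)s}\tau$, and we may set $\sigma(\eta):=\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:pb}}

Let $\eta\in X$ be the image of the generic point of $Z$. Define $\drefl f(\sigma)$ as the image of $\sigma(\eta)$ in $W\Om^i_{k(Z)}[1/p]$.

As in the proof of Lemma~\ref{lem:local}, choose smooth alterations $\pi:Y\to X$ and $h:Z'\to Z$, and a morphism $a:Z'\to Y$ with $\pi\circ a=f\circ h$. Proposition~\ref{prop:value} gives
\begin{equation}\label{eq:pb}
h^*\bigl(\drefl f(\sigma)\bigr)=a^*\sigma_Y.
\end{equation}
The right side is regular on $Z'$. After clearing the denominator, Lemma~\ref{lem:descent} shows that $\drefl f(\sigma)$ lies in $H^0(Z,W\Om^{[i]}_Z)[1/p]$. If $\eta$ is a smooth point, then $\sigma(\eta)$ is the usual restriction and has no denominator.

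Now let $Z$ be $\bQ_p$-rational, and let $\zeta\in Z$ be a point such that Proposition~\ref{prop:value} applies to both $\zeta$ and $f(\zeta)$. Restrict \eqref{eq:pb} to a point of $Z'$ over $\zeta$. This shows that the value of $\drefl f(\sigma)$ at $\zeta$ is the image of $\sigma(f(\zeta))$, which is the composition law.

Finally, the images of $\pi$, $h$ and $a$ meet the smooth loci of their targets. Any functor compatible with the usual pull-back must therefore satisfy \eqref{eq:pb}. Since $h^*$ is injective, it equals $\drefl$. \qed

\begin{rem}[The remaining cases]\label{rem:open}
The restrictions on $c$ and $i$ are used only to show that $K^j_E$, which has no slope $0$, has no slope $j$. This would follow if the Frobenius polynomials of its specialisations to finite fields had rational coefficients, as the standard conjectures predict. Theorem~\ref{thm:pb} would then hold for all morphisms. We do not know how to prove this.
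\end{rem}

\subsection{Proof of Corollary~\ref*{cor:hodge}}

Let $Y\to X$ be a Galois alteration with group $G$. By Theorem~\ref{thm:ext}, $H^0(X_\reg,W\Om^i)$ embeds into $H:=H^0(Y,W\Om^i_Y)^G$. The module $H$ is finite and free over $W(k)$, and $H[1/p]$ is the slope $i$ part of $H^i_{\mathrm{crys}}(Y)^G[1/p]$, by \cite[II.2--3]{Ill}.

For $s$ large, the elements of $\phi^sH$ are defined over $k(X)$. They are reflexive Witt differentials by Lemma~\ref{lem:descent}. The two modules therefore have the same rank. Hard Lefschetz for a $G$-invariant ample class shows that this rank is the multiplicity of the slope $0$, which is $\dim H^i_\et(Y,\bQ_p)^G$. By the Leray spectral sequence and $\bQ_p$-rationality, it equals $\dim H^i_\et(X,\bQ_p)$.

A globally $F$-regular variety is $F$-rational and has $H^i(X,\sO_X)=0$ for $i>0$. The Artin--Schreier sequence then gives $H^i_\et(X,\bQ_p)=0$. \qed

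\end{document}
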